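\documentclass{amsart}

\usepackage[a4paper,hmargin=3.4cm,vmargin=3.6cm]{geometry}
\usepackage{amsfonts,amssymb}
\usepackage{hyperref}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\ptl}{\partial}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\mm}{\mathbb{M}}
\newcommand{\escpr}[1]{\langle #1\rangle}
\newcommand{\Sg}{\Sigma}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\indo}{\mathcal{I}}
\newcommand{\ind}{\mathcal{Q}}
\newcommand{\harm}{\mathcal{H}}
\newcommand{\II}{\mathrm{II}}

\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}

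\title[Free boundary stable surfaces in convex bodies]
{Embedded free boundary stable surfaces in convex bodies have genus zero}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $M$ be a smooth convex body in $\rr^3$ or $\sph^3$. We prove that a compact, connected, embedded surface with free boundary in $\ptl M$ which is stable for the area under a volume constraint has genus zero, and that its mean convex side is a topological ball. This applies in particular to isoperimetric surfaces. In a strictly convex body of $\rr^3$ we also show that an immersed stable surface with connected boundary is a disk. Finally, we construct a strictly convex body containing a strictly stable embedded annulus, so that stability does not force the boundary to be connected.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

The \emph{partitioning problem} in a convex body $M$ of $\rr^3$ asks for a surface of least area among those dividing $M$ into two pieces of prescribed volumes. Its solutions, the \emph{isoperimetric surfaces}, are embedded, have constant mean curvature, and meet $\ptl M$ orthogonally. They are also \emph{stable}: the second derivative of the area is nonnegative for every volume-preserving deformation which keeps the boundary in $\ptl M$. Explicit solutions can only be expected in very special bodies, and a basic question is what convexity alone says about the \emph{topology} of a stable surface.

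Without the volume constraint this question is well understood. In a $3$-manifold of non-negative scalar curvature and mean convex boundary, a compact two-sided second order minimum of the area with non-empty free boundary is a disk or a flat cylinder. This is due to Chen, Fraser and Pang \cite{cfp} and to Ambrozio \cite{ambrozio}, and it was extended to manifolds with density by Castro and Rosales \cite{castro-rosales}. The latter paper also characterizes stability under a volume constraint, but leaves aside the topology of the corresponding surfaces. Their topology is our subject, for constant density. The difficulty is that test functions must now have mean zero, which rules out the positive ones used in those works.

The first estimates were obtained by Ros and Vergasta \cite{ros-vergasta} in 1995. For a stable surface of genus $g$ with $m$ boundary components in a strictly convex body, they proved that either $g\leq 1$ and $m\leq 3$, or $g\in\{2,3\}$ and $m=1$. Ros \cite{ros-free} showed that $g\leq 1$, with $m\leq 2$ if $g=1$, even in mean convex domains. Genus one was excluded for the round ball by Nunes \cite{nunes}, who thus completed the classification begun in \cite{ros-vergasta}; see Wang and Xia \cite{wang-xia} for balls of any dimension. Stable surfaces are also classified in convex cones \cite{cones}. These classifications rely on the rotations, dilations or conformal transformations of the domain. For a general convex body, to our knowledge, genus one has not been excluded, not even for isoperimetric surfaces; see \cite{acs2026} for a recent account of the subject. It is expected that isoperimetric surfaces in strictly convex bodies are disks, see Ros \cite{ros-survey}. Jerison \cite[Conj.~2.3]{jerison} has conjectured that they are Lipschitz graphs, which would also force $g=0$.

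Our main result settles the question of the genus for embedded surfaces in every smooth convex body. In Theorem~\ref{th:main} we prove the following:
\begin{quotation}
\emph{A compact, connected, embedded, free boundary stable surface in a smooth convex body of $\rr^3$ or $\sph^3$ has genus zero, and its mean convex side is homeomorphic to a ball.}
\end{quotation}
No symmetry, pinching or strict convexity is assumed. As a consequence, in a strictly convex body of $\rr^3$ all isoperimetric surfaces have genus zero, and all isoperimetric regions of less than half the volume are topological balls, see Corollary~\ref{cor:isop}. The same proof gives genus zero for embedded stable capillary surfaces whose contact angle, measured in the mean convex side, is at most $\pi/2$.

In Section~\ref{subsec:immersed} we allow self-intersections. By a different argument we obtain in Theorem~\ref{th:immersed}:
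\begin{quotation}
\emph{A compact, connected, oriented, immersed, free boundary stable surface with connected boundary in a strictly convex body of $\rr^3$ is a disk.}
\end{quotation}

One might hope that all stable surfaces in a strictly convex body are disks. Short round cylinders in a slab are stable \cite{athanassenas}, \cite{vogel}, but they become unstable as soon as the walls are made strictly convex along their boundary. However, Theorem~\ref{th:annulus} shows that this hope fails:
\begin{quotation}
\emph{There is a smooth strictly convex body in $\rr^3$ which contains an embedded, strictly stable, free boundary annulus.}
\end{quotation}
Thus the second variation alone cannot prove that isoperimetric surfaces are disks. We do not settle that conjecture; what remains of it is the connectedness of the boundary. Neither do we decide whether there are stable surfaces of genus zero with $m=3$, or non-embedded ones with $g=1$ and $m=2$.

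We close the introduction with the idea of the main proof. The Euclidean coordinates of a harmonic vector field $X$ on a surface $\Sg$, tangent to $\ptl\Sg$, have mean zero. These test functions were used by Ros \cite{ros-onesided}, \cite{ros-free}, to whom the minimal case goes back, and later in \cite{acs}, \cite{cavalcante-oliveira} and \cite{hong-saturnino}, among others. When the mean curvature does not vanish, they produce a term $\int_\Sg\escpr{BX,X}\,da$ of unknown sign, where $B$ is the shape operator. The usual remedy is to cancel this term with the one given by the rotated field. The coordinates of that field need not have mean zero, and the resulting dimension count does not reach genus one. We determine the sign of the term instead. If $\Sg$ has a handle, then some $X\neq 0$ extends to a harmonic field on the mean convex side of $\Sg$, and Reilly's formula shows that the term is nonpositive for this $X$. Reilly's formula \cite{reilly} was applied on one side of an embedded minimal surface by Choi and Wang \cite{choi-wang} and, for free boundaries, by Fraser and Li \cite{fraser-li}; its version for differential forms is due to Raulot and Savo \cite{raulot-savo}. In those papers it gives lower bounds for eigenvalues, whereas here it selects a deformation which decreases the area.

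\section{Preliminaries}
\label{sec:prelim}

For $c\in\{0,1\}$ we denote by $\mm(c)$ the space $\rr^3$ if $c=0$, and the unit sphere $\sph^3\subset\rr^4$ if $c=1$. We write $x$ for the position vector in $\rr^{3+c}$ and $D$ for the Levi-Civita connection of $\mm(c)$. A \emph{convex body} is a compact domain $M\subset\mm(c)$ with smooth boundary, diffeomorphic to a closed ball, such that the form $\II(v,w):=\escpr{D_v\eta,w}$ is positive semidefinite on $\ptl M$. Here $\eta$ is the outer unit normal. We say that $M$ is \emph{strictly convex} if $\II$ is positive definite, and we put $h_{\ptl M}:=\tr\II$.

By a \emph{surface} in $M$ we mean a smooth, compact, connected, oriented surface $\Sg$ with non-empty boundary, immersed in $M$ transversally to $\ptl M$, with $\text{int}(\Sg)\subset\text{int}(M)$ and $\ptl\Sg\subset\ptl M$. Given a unit normal $N$, we define $Bv:=D_vN$ and $h:=\tr B$, so that $h=2$ for the outer normal to the unit sphere of $\rr^3$. If $K$ is the Gauss curvature of $\Sg$, then
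\begin{equation}
\label{eq:gauss}
K=c+\det B,\qquad |B|^2=h^2-2\det B,\qquad B^2=hB-(\det B)\,\mathrm{Id}.
\end{equation}
We use $\nabla$ for the gradient and the connection of $\Sg$, and $\overline\nabla$ for the ambient gradient. The elements of volume, area and length are $dv$, $da$ and $dl$, and $A(\Sg)$ is the area of $\Sg$.

Along $\ptl\Sg$, let $T$ be a unit tangent, $\nu$ the outer conormal, and $\kappa:=\escpr{D_T\nu,T}$ the geodesic curvature. The \emph{contact angle} $\theta\in(0,\pi)$ and the unit vector $\bar\nu$ tangent to $\ptl M$ are defined by
\[
\eta=\sin\theta\,\nu-\cos\theta\,N,\qquad \bar\nu=\cos\theta\,\nu+\sin\theta\,N.
\]
We call $\Sg$ \emph{stationary} if $h$ and $\theta$ are constant. For $\theta=\pi/2$ we say that $\Sg$ has \emph{free boundary}, and we obtain the critical points of the area under a volume constraint. The other values of $\theta$ correspond to capillary surfaces. The \emph{index form} of a stationary surface is the symmetric bilinear form given by
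\begin{equation}
\label{eq:index}
\indo(u,u):=\int_\Sg\big\{|\nabla u|^2-(|B|^2+2c)\,u^2\big\}\,da-\int_{\ptl\Sg}q\,u^2\,dl,
\end{equation}
where
\[
q:=\frac{\II(\bar\nu,\bar\nu)+\cos\theta\,\escpr{B\nu,\nu}}{\sin\theta}.
\]
By the second variation formula \cite{ros-vergasta}, \cite{ros-souam}, see also \cite[Sect.~3]{castro-rosales}, a stationary surface is \emph{stable} if and only if $\indo(u,u)\geq 0$ for all $u\in C^\infty(\Sg)$ with $\int_\Sg u\,da=0$. It is \emph{strictly stable} if the inequality is strict for all such $u\neq 0$.

Differentiating the expression for $\eta$ along $\ptl\Sg$ gives $\II(T,T)=\kappa\sin\theta-\cos\theta\,\escpr{BT,T}$. Therefore
\begin{equation}
\label{eq:kq}
\kappa+q=\frac{h_{\ptl M}+h\cos\theta}{\sin\theta}.
\end{equation}
In the free boundary case $\nu=\eta$, $\kappa=\II(T,T)$ and $q=\II(N,N)$.

Reversing $N$ changes $(h,\theta)$ into $(-h,\pi-\theta)$ and preserves $\indo$. \emph{We always choose $N$ so that $h\geq 0$.} If $\Sg$ is embedded, then $M\setminus\Sg$ has two components. The closure $\Om$ of the one having $N$ as outer normal is the \emph{mean convex side} of $\Sg$. It is a manifold with corners, whose faces $\Sg$ and $S:=\Om\cap\ptl M$ meet along $\ptl\Sg$ with interior angle $\theta$.

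Finally, we recall two classical facts. Let $\harm(\Sg)$ be the space of smooth vector fields $X$ tangent to $\Sg$ such that $\nabla X$ is symmetric and traceless, and $\escpr{X,\nu}=0$ on $\ptl\Sg$. The dual $1$-form of such a field is closed and coclosed. By the Hodge theorem for manifolds with boundary, taking its cohomology class gives an isomorphism
\begin{equation}
\label{eq:hodge}
\harm(\Sg)\cong H^1(\Sg;\rr).
\end{equation}
The dimension of these spaces is $2g+m-1$, where $g$ is the genus of $\Sg$ and $m$ is the number of components of $\ptl\Sg$.

The second fact is Kadlec's regularity theorem \cite[Thm.~3.2.1.2]{grisvard}. Let $G\subset\rr^3$ be bounded, open and convex, and let $(a_{ij})$ be symmetric, uniformly elliptic and Lipschitz on $\overline G$. If $u\in W^{1,2}_0(G)$ and $\sum_{i,j}\ptl_i(a_{ij}\ptl_ju)\in L^2(G)$, then $u\in W^{2,2}(G)$.

\section{Harmonic vector fields on stationary surfaces}
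\label{sec:harmonic}

In this section we evaluate the index form on the coordinates of a field in $\harm(\Sg)$. Then we determine the sign of the result for those fields whose cohomology class comes from the mean convex side. The first computation is known, compare \cite{ros-free}, \cite{cavalcante-oliveira} and \cite{hong-saturnino}; we include its short proof.

\begin{lemma}
\label{lem:trace}
Let $\Sg$ be a stationary surface in a convex body $M\subset\mm(c)$, and let $X\in\harm(\Sg)$. Then the coordinates $X_i$ of $X$ in $\rr^{3+c}$ have mean zero, and
\begin{equation}
\label{eq:trace}
\begin{split}
\sum_i\indo(X_i,X_i)&=h\int_\Sg\escpr{BX,X}\,da-(h^2+2c)\int_\Sg|X|^2\,da
\\
&\quad-\int_{\ptl\Sg}\frac{h_{\ptl M}+h\cos\theta}{\sin\theta}\,|X|^2\,dl.
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
We have $X_i=\escpr{X,\nabla x_i}=\divv_\Sg(x_iX)$. This integrates to zero because $\escpr{X,\nu}=0$.

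The derivative of $X:\Sg\to\rr^{3+c}$ in the direction $v$ is $\nabla_vX-\escpr{Bv,X}N-c\,\escpr{v,X}\,x$. Hence
\[
\sum_i|\nabla X_i|^2=|\nabla X|^2+|BX|^2+c\,|X|^2.
\]
Bochner's formula reads $\frac12\Delta_\Sg|X|^2=|\nabla X|^2+K|X|^2$. Along $\ptl\Sg$ the field $X$ is proportional to $T$, and the symmetry of $\nabla X$ gives
\[
\tfrac12\,\ptl_\nu|X|^2=\escpr{\nabla_XX,\nu}=-\kappa\,|X|^2.
\]
It follows that $\int_\Sg|\nabla X|^2\,da=-\int_\Sg K|X|^2\,da-\int_{\ptl\Sg}\kappa\,|X|^2\,dl$. Substituting into \eqref{eq:index} we get
\[
\sum_i\indo(X_i,X_i)=\int_\Sg\big\{|BX|^2-(K+|B|^2+c)\,|X|^2\big\}\,da-\int_{\ptl\Sg}(\kappa+q)\,|X|^2\,dl.
\]
The claim now follows from \eqref{eq:gauss} and \eqref{eq:kq}.
\end{proof}

Suppose that $\Sg$ is embedded, with mean convex side $\Om$. We denote by $\harm_\Om(\Sg)$ the subspace of $\harm(\Sg)$ which corresponds under \eqref{eq:hodge} to the image of the restriction map $H^1(\Om;\rr)\to H^1(\Sg;\rr)$. Given $X\in\harm_\Om(\Sg)$, we consider vector fields $Y$ on $\Om$ subject to
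\begin{equation}
\label{eq:bc}
Y^\top=X\ \text{ on }\Sg,\qquad\escpr{Y,\eta}=0\ \text{ on }S,
\end{equation}
where $Y^\top$ is the part tangent to $\Sg$. We call $Y$ \emph{closed} if its dual $1$-form is closed, that is, if $DY$ is symmetric. The next lemma provides a harmonic extension of $X$ with enough regularity at the edge $\ptl\Sg$.

\begin{lemma}
\label{lem:extension}
Let $\Sg$ be an embedded stationary surface with $\theta\leq\pi/2$ in a convex body $M\subset\mm(c)$, and let $X\in\harm_\Om(\Sg)$. Then there are closed vector fields $V_0$ and $V$ on $\Om$, both satisfying \eqref{eq:bc}, such that
\begin{itemize}
\item[(i)] $V_0$ is smooth on $\Om$,
\item[(ii)] $V$ is smooth on $\Om\setminus\ptl\Sg$, belongs to $W^{1,2}(\Om)$, and $\divv V=0$.
\end{itemize}
\end{lemma}

\begin{proof}
By the definition of $\harm_\Om(\Sg)$, there is a smooth closed field $V_1$ on $\Om$ such that $V_1^\top-X$ is the gradient of a smooth function on $\Sg$. After subtracting the gradient of an extension of this function, we may assume that $V_1^\top=X$.

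Choose smooth functions $s,t$ on $\Om$ such that $s=0$ and $\overline\nabla s=-N$ on $\Sg$, $s>0$ on $\Om\setminus\Sg$, and $t$ agrees near $S$ with the distance to $\ptl M$. Let $a$ be a smooth extension of $\escpr{V_1,N}$ to $\Om$. The closed field $V_2:=V_1+\overline\nabla(as)$ equals $X$ on $\Sg$. In particular $\escpr{V_2,\eta}=0$ along $\ptl\Sg$. Since $s|_S$ is a defining function for $\ptl\Sg$ in $S$, we can write $\escpr{V_2,\eta}=bs$ on $S$ for some $b\in C^\infty(\Om)$. The function $bst$ vanishes on $\Sg$, and its gradient on $S$ is $-bs\,\eta$. Hence $V_0:=V_2+\overline\nabla(bst)$ is smooth, closed, and satisfies \eqref{eq:bc}.

Let $\varphi$ minimize $\int_\Om|V_0+\overline\nabla\varphi|^2\,dv$ among the functions in $W^{1,2}(\Om)$ with zero trace on $\Sg$. It is a weak solution of
\[
\Delta\varphi=-\divv V_0\ \text{ in }\Om,\qquad\varphi=0\ \text{ on }\Sg,\qquad\ptl_\eta\varphi=0\ \text{ on }S.
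\]
By the regularity theory for the Dirichlet and Neumann problems, $\varphi$ is smooth on $\Om\setminus\ptl\Sg$. We put $V:=V_0+\overline\nabla\varphi$. It only remains to prove that $\varphi$ is of class $W^{2,2}$ near each point of $\ptl\Sg$.

Near such a point take Fermi coordinates $(y_1,y_2,y_3)$ relative to $\ptl M$. Here $y_3$ is the distance to $\ptl M$, and on $\ptl M$ we let $y_2$ be the signed distance to $\ptl\Sg$, positive in $S$. The metric takes the form $dy_3^2+\sum_{i,j\leq2}g_{ij}(y)\,dy_i\,dy_j$. Since the contact angle is $\theta$, the set $\Om$ is given locally by
\[
y_3\geq0,\qquad y_2\geq y_3\cot\theta+y_3^2\,F(y_1,y_3),
\]
with $F$ smooth. Extend $\varphi$, $\divv V_0$ and the $g_{ij}$ as even functions of $y_3$. By the Neumann condition, the extension of $\varphi$ is a weak solution of an elliptic equation in divergence form, with Lipschitz coefficients and bounded right-hand side, in the region
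\[
y_2>|y_3|\cot\theta+y_3^2\,F(y_1,|y_3|).
\]
It vanishes on the graph bounding this region. The change of variables $z_1=y_1$, $z_2=y_2-y_3^2F(y_1,|y_3|)$, $z_3=y_3$ is of class $C^{1,1}$, and so is its inverse. Thus it preserves $W^{2,2}$ and the above properties of the equation. The region becomes $\{z_2>|z_3|\cot\theta\}$, which is convex because $\theta\leq\pi/2$.

Let $G$ be the intersection of this convex set with a small ball around our point, and let $\zeta$ be a smooth cut-off function supported in the ball. Then $\zeta\varphi\in W^{1,2}_0(G)$ solves an equation with the same coefficients and right-hand side in $L^2(G)$. Kadlec's theorem gives $\zeta\varphi\in W^{2,2}(G)$, which finishes the proof.
\end{proof}

The following inequality is the key step of the paper. It does not use stability.

\begin{proposition}
\label{prop:sign}
Let $\Sg$ be an embedded stationary surface with $h\geq0$ and $\theta\leq\pi/2$ in a convex body $M\subset\mm(c)$. Then
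\[
\int_\Sg\escpr{BX,X}\,da\leq0\qquad\text{for every }X\in\harm_\Om(\Sg).
\]
\end{proposition}

\begin{proof}
The Ricci curvature of $\mm(c)$ is $2c$, so every smooth field $Y$ on $\Om$ satisfies
\begin{equation}
\label{eq:pointwise}
\divv\big((\divv Y)\,Y-D_YY\big)=(\divv Y)^2-\tr(DY\circ DY)-2c\,|Y|^2.
\end{equation}
Along $\Sg$ write $Y=Z+wN$, with $Z$ tangent. Then
\begin{align*}
\divv Y&=\divv_\Sg Z+hw+\escpr{D_NY,N},
\\
\escpr{D_YY,N}&=Z(w)-\escpr{BZ,Z}+w\,\escpr{D_NY,N},
\end{align*}
and consequently
\[
\escpr{(\divv Y)\,Y-D_YY,N}=w\divv_\Sg Z-Z(w)+hw^2+\escpr{BZ,Z}.
\]
The same formula holds along $S$, with $\eta$, $\II$ and $h_{\ptl M}$ in place of $N$, $B$ and $h$.

Assume that $Y$ satisfies \eqref{eq:bc}. On $S$ the normal component vanishes, and only the term $\II(Y,Y)$ remains. On $\Sg$ we have $Z=X$, so that $\divv_\Sg Z=0$ and $\int_\Sg Z(w)\,da=\int_{\ptl\Sg}w\,\escpr{X,\nu}\,dl=0$. Integration of \eqref{eq:pointwise} therefore yields
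\begin{equation}
\label{eq:reilly}
\begin{split}
\int_\Om\big\{(\divv Y)^2&-\tr(DY\circ DY)-2c\,|Y|^2\big\}\,dv
\\
&=\int_\Sg\big\{h\,\escpr{Y,N}^2+\escpr{BX,X}\big\}\,da+\int_S\II(Y,Y)\,da.
\end{split}
\end{equation}

We claim that \eqref{eq:reilly} also holds for the field $V$ of Lemma~\ref{lem:extension}. Put $U:=V-V_0\in W^{1,2}(\Om)$, and let $\rho$ be the distance to $\ptl\Sg$. For small $\rho_0>0$ we have
\begin{equation}
\label{eq:hardy}
\int_{\Om\cap\{\rho<\rho_0\}}\frac{|U|^2}{\rho^2\log^2\rho}\,dv<+\infty.
\end{equation}
To see this, extend $U$ from the Lipschitz domain $\Om$, cut it off inside a tubular neighborhood of $\ptl\Sg$, and apply on almost every normal disk Hardy's inequality $\int u^2/(\rho^2\log^2\rho)\leq4\int|\nabla u|^2$, which holds for $u$ in $W^{1,2}_0$ of the unit disk.

Fix a smooth function $\beta:\rr\to[0,1]$ with $\beta=1$ on $(-\infty,1]$ and $\beta=0$ on $[2,+\infty)$. For small $\eps>0$ define
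\[
\beta_\eps:=\beta\Big(\frac{\log\rho}{\log\eps}\Big),\qquad Y_\eps:=V_0+\beta_\eps U.
\]
The field $Y_\eps$ is smooth on $\Om$ and satisfies \eqref{eq:bc}. The gradient of $\beta_\eps$ is supported in $\{\eps^2\leq\rho\leq\eps\}$, where it is bounded by $C/(\rho\,|\log\rho|)$ with $C$ independent of $\eps$. By \eqref{eq:hardy} and dominated convergence, $Y_\eps\to V$ in $W^{1,2}(\Om)$, and so the traces converge in $L^2(\ptl\Om)$. Every term in \eqref{eq:reilly} passes to the limit, which proves the claim.

Since $DV$ is symmetric and traceless, we obtain
\[
\int_\Sg\escpr{BX,X}\,da=-\int_\Om\big(|DV|^2+2c\,|V|^2\big)\,dv-h\int_\Sg\escpr{V,N}^2\,da-\int_S\II(V,V)\,da.
\]
The right-hand side is nonpositive because $h\geq0$ and $M$ is convex.
\end{proof}

\section{Topology of compact stable surfaces}
\label{sec:main}

We now prove the results stated in the introduction. Recall that our surfaces are compact, connected and oriented, have non-empty boundary, and satisfy $h\geq0$.

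\subsection{Embedded surfaces in convex bodies}
\label{subsec:embedded}

The hypothesis on the angle in the next theorem is automatic for free boundary surfaces.

\begin{theorem}
\label{th:main}
Let $M$ be a convex body in $\rr^3$ or $\sph^3$. Let $\Sg$ be an embedded stable surface in $M$ whose contact angle, measured in the mean convex side $\Om$, satisfies $\theta\leq\pi/2$. Then $\Sg$ has genus zero. Moreover, if $\Sg$ has free boundary or $h>0$, then $\Om$ is homeomorphic to a closed ball and every component of $\Om\cap\ptl M$ is a disk.
\end{theorem}

\begin{proof}
We start with two topological observations. First, as $H^1(M;\rr)=0$, the Mayer--Vietoris sequence for the two sides of $\Sg$ shows that the restriction $H^1(\Om;\rr)\to H^1(\Sg;\rr)$ is injective. Hence $\harm_\Om(\Sg)\cong H^1(\Om;\rr)$.

Second, all the conclusions follow if $\harm_\Om(\Sg)=0$. Indeed, the closed surface $\ptl\Om=\Sg\cup S$ is connected, because every component of $S$ meets $\ptl\Sg$. By Poincar\'e--Lefschetz duality, $\dim H^1(\ptl\Om;\rr)\leq2\dim H^1(\Om;\rr)=0$, so $\ptl\Om$ is a sphere. Thus $\Sg$ has genus zero and, as it is connected, the components of $S$ are disks. By Alexander's theorem, the domain $\Om$ bounded by this piecewise smooth sphere is a ball.

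Suppose now that $h>0$ or $c=1$, and take $X\in\harm_\Om(\Sg)$. Its coordinates have mean zero, and $h_{\ptl M}+h\cos\theta\geq0$. From stability, Lemma~\ref{lem:trace} and Proposition~\ref{prop:sign} we get
\[
0\leq\sum_i\indo(X_i,X_i)\leq-(h^2+2c)\int_\Sg|X|^2\,da.
\]
So $X=0$, and the theorem holds in this case.

It remains to consider $h=c=0$. For any $X\in\harm(\Sg)$, stability and \eqref{eq:trace} imply that
\begin{equation}
\label{eq:equality}
\indo(X_i,X_i)=0\ \text{ for all }i,\qquad h_{\ptl M}\,|X|^2=0\ \text{ on }\ptl\Sg.
\end{equation}
Thus $X_i$ minimizes the index form among functions of mean zero. It follows that there is $\lambda_i\in\rr$ with $\indo(X_i,u)=\lambda_i\int_\Sg u\,da$ for all $u\in C^\infty(\Sg)$, and integration by parts gives $\ptl_\nu X_i=qX_i$ on $\ptl\Sg$. Taking the part tangent to $\Sg$ we find $\nabla_\nu X=qX$. Since $\nabla X$ is traceless and $\nabla_TT$ is proportional to $\nu$, we deduce that
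\[
T\escpr{X,T}=\escpr{\nabla_TX,T}=-\escpr{\nabla_\nu X,\nu}=-q\,\escpr{X,\nu}=0.
\]
Hence, if $X$ vanishes at a point of $\ptl\Sg$, then it vanishes along a whole boundary curve. In that case $X\equiv0$, because its dual form is the real part of a holomorphic $1$-form. Therefore, for any $p\in\ptl\Sg$, the functional $X\mapsto\escpr{X,T}(p)$ is injective on $\harm(\Sg)$. This gives $2g+m-1\leq1$, and so $g=0$.

Finally, assume in addition that $\theta=\pi/2$, and suppose that $\harm(\Sg)\neq0$. Then $\Sg$ is an annulus, and \eqref{eq:equality} yields $h_{\ptl M}=0$ along $\ptl\Sg$. By convexity $\kappa=\II(T,T)=0$. The Gauss--Bonnet theorem gives $\int_\Sg K\,da=0$, and since $2K=-|B|^2$, the surface is a plane section of $M$. Such a section is a disk, a contradiction. Hence $\harm(\Sg)=0$, and the proof is complete.
\end{proof}

An \emph{isoperimetric region} in $M$ is a set of volume strictly between $0$ and $\mathrm{vol}(M)$ which minimizes the perimeter relative to $\text{int}(M)$ among sets of the same volume. We identify it with the closure of its open representative.

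\begin{corollary}
\label{cor:isop}
Let $E$ be an isoperimetric region in a strictly convex body $M\subset\rr^3$, and let $\Sg$ be the closure of $\ptl E\cap\mathrm{int}(M)$. Then $\Sg$ is a connected surface of genus zero with at most three boundary components. If $\mathrm{vol}(E)<\mathrm{vol}(M)/2$, then $E$ is homeomorphic to a closed ball.
\end{corollary}

\begin{proof}
By the regularity results in \cite{gmt} and \cite{gruter}, $\Sg$ is smooth and embedded, has constant mean curvature, and meets $\ptl M$ only along $\ptl\Sg$, orthogonally. Its index form is nonnegative on functions of mean zero. The characteristic function of any component has negative index form, since either $\II(N,N)>0$ on its boundary or the component is closed and $B\not\equiv0$. Hence $\Sg$ is connected. If it were closed, then it would be a round sphere by Alexandrov's theorem. Translating it until it touches $\ptl M$ would give a minimizer contradicting the above regularity. So Theorem~\ref{th:main} applies and $g=0$. The bound $m\leq3$ is the one of Ros and Vergasta \cite{ros-vergasta} recalled in the introduction.

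The least perimeter $I(v)$ for volume $v$ is a concave function of $v$ \cite{sz}, and it is symmetric about $\mathrm{vol}(M)/2$. So it is nondecreasing on $(0,\mathrm{vol}(M)/2)$. Suppose that $\mathrm{vol}(E)$ lies in this interval. If the mean curvature of $\Sg$ with respect to the outer normal of $E$ were negative, then a small outward deformation would increase the volume and decrease the perimeter, against the monotonicity of $I$. Thus $E$ can be taken as the mean convex side of $\Sg$, and it is a ball by Theorem~\ref{th:main}.
\end{proof}

\subsection{Immersed surfaces with connected boundary}
\label{subsec:immersed}

An immersed surface need not bound a region, and Proposition~\ref{prop:sign} is no longer available. When $\ptl\Sg$ is connected we compare instead two estimates for $h^2A(\Sg)$. The upper one is due to Nunes \cite{nunes}, and we recall its proof.

\begin{lemma}
\label{lem:nunes}
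Let $\Sg$ be a free boundary stable surface of genus $g$ immersed in a strictly convex body $M\subset\rr^3$. Then
\[
h^2A(\Sg)+\int_{\ptl\Sg}\big(2\,\II(T,T)+\II(N,N)\big)\,dl\leq4\pi\,(2-g).
\]
\end{lemma}

\begin{proof}
The coordinates of $N$ satisfy $\Delta_\Sg N_i+|B|^2N_i=0$ and
\[
\sum_i\indo(N_i,N_i)=-\int_{\ptl\Sg}\II(N,N)\,dl<0.
\]
Choose $i$ with $\indo(N_i,N_i)<0$. By stability $\int_\Sg N_i\,da\neq0$. Let $u$ vanish on $\ptl\Sg$, so that $\indo(u,N_i)=0$, and take $\lambda\in\rr$ such that $u-\lambda N_i$ has mean zero. Then $0\leq\indo(u,u)+\lambda^2\,\indo(N_i,N_i)$. Hence $\indo(u,u)\geq0$ whenever $u=0$ on $\ptl\Sg$.

By a theorem of Gabard \cite{gabard}, there is a conformal branched covering $\Phi$ of degree at most $g+m$ from $\Sg$ onto the closed upper hemisphere of $\sph^2$, which sends $\ptl\Sg$ to the equator. Identify the hemisphere conformally with the unit disk, and compose $\Phi$ with $z\mapsto(z+a)/(1+\bar az)$, where $|a|<1$. The mean value of $(\Phi_1,\Phi_2)$ is then a continuous function of $a$, which extends continuously by the identity to $|a|=1$. So it vanishes for some $a$. For this choice $\indo(\Phi_i,\Phi_i)\geq0$ for $i=1,2,3$, as $\Phi_3=0$ on $\ptl\Sg$. Adding these inequalities we obtain
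\[
\int_\Sg|B|^2\,da+\int_{\ptl\Sg}\II(N,N)\,dl\leq\int_\Sg|\nabla\Phi|^2\,da\leq4\pi\,(g+m).
\]
On the other hand, \eqref{eq:gauss} and the Gauss--Bonnet theorem give
\[
\int_\Sg|B|^2\,da=h^2A(\Sg)+2\int_{\ptl\Sg}\II(T,T)\,dl-4\pi\,(2-2g-m),
\]
and the claim follows.
\end{proof}

The lower estimate comes from counting the directions whose height function attains its maximum in the interior, as in the Chern--Lashof inequality. A related count for hypersurfaces lying outside a convex set appears in \cite{cgr}.

\begin{lemma}
\label{lem:crofton}
Let $\Sg$ be a compact oriented surface immersed in $\rr^3$, with constant $h>0$ and non-empty connected boundary. If $\ell$ is the length of the closed curve $\nu:\ptl\Sg\to\sph^2$, then
\[
h^2A(\Sg)\geq4\,(2\pi-\ell).
\]
\end{lemma}

\begin{proof}
For $v\in\sph^2$, let $n(v)$ be the number of zeros of $\escpr{\nu,v}$ on $\ptl\Sg$. By Crofton's formula, the integral of $n$ over $\sph^2$ equals $4\ell$. For almost every $v$ these zeros are simple, so that $n(v)$ is even. Hence the set $\{n>0\}$ has area at most $2\ell$. Since $\ptl\Sg$ is connected, the complement of this set is the disjoint union of
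\[
P:=\{v\in\sph^2\,;\,\escpr{\nu,v}<0\text{ on }\ptl\Sg\}
\]
and $-P$. So the area of $P$ is at least $2\pi-\ell$.

If $v\in P$, then $\escpr{x,v}$ has negative outer derivative along $\ptl\Sg$, and attains its maximum at an interior point. At this point $N=\pm v$, and the Hessian $-\escpr{N,v}B$ is negative semidefinite. As $h>0$, we must have $N=v$ and $K\geq0$ there. Thus $P\subset N(\{K\geq0\})$. By the area formula and the inequality $K\leq h^2/4$,
\[
2\pi-\ell\leq\int_{\{K\geq0\}}K\,da\leq\frac{h^2}{4}\,A(\Sg).\qedhere
\]
\end{proof}

\begin{theorem}
\label{th:immersed}
Let $\Sg$ be a free boundary stable surface immersed in a strictly convex body $M\subset\rr^3$. If $\ptl\Sg$ is connected, then $\Sg$ is a disk.
\end{theorem}

\begin{proof}
Suppose first that $h=0$. By stability and \eqref{eq:trace}, every $X\in\harm(\Sg)$ vanishes along $\ptl\Sg$, and hence everywhere. So $\Sg$ is a disk by \eqref{eq:hodge}.

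Suppose now that $h>0$. Along $\ptl\Sg$ we have $\nu=\eta$, and $\II(T,N)^2\leq\II(T,T)\,\II(N,N)$ by convexity. Therefore
\[
|D_T\nu|^2=\II(T,T)^2+\II(T,N)^2\leq\Big(\II(T,T)+\frac12\,\II(N,N)\Big)^2.
\]
So the boundary integral in Lemma~\ref{lem:nunes} is at least $2\ell$. Together with Lemma~\ref{lem:crofton}, this gives
\[
4\pi\,(2-g)\geq h^2A(\Sg)+2\ell\geq\frac12\,h^2A(\Sg)+4\pi>4\pi.
\]
We conclude that $g=0$.
\end{proof}

\begin{remark}
By Theorem~\ref{th:immersed} and the estimate of Ros \cite{ros-free} recalled in the introduction, a free boundary stable surface of positive genus in a strictly convex body of $\rr^3$ would have $g=1$ and $m=2$. By Theorem~\ref{th:main} it could not be embedded.
\end{remark}

\subsection{Stable annuli in strictly convex bodies}
\label{subsec:annulus}

We finally show that the conclusion $g=0$ in Theorem~\ref{th:main} cannot be improved to ``$\Sg$ is a disk'', and that the hypothesis on $\ptl\Sg$ in Theorem~\ref{th:immersed} is necessary. The example is a piece of an unduloid close to a cylinder. It starts just before a neck, and ends between the next inflection circle and the next bulge.

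\begin{theorem}
\label{th:annulus}
There is a strictly convex body of revolution $M\subset\rr^3$ containing an embedded, strictly stable, free boundary annulus.
\end{theorem}

\begin{proof}
We first choose the surface. For a positive function $r(z)$, put $w:=(1+r'^2)^{-1/2}$. The surface of revolution $(r(z)\cos\alpha,r(z)\sin\alpha,z)$ has unit normal $N=w\,(\cos\alpha,\sin\alpha,-r')$, area element $(r/w)\,dz\,d\alpha$, and $h=w/r-r''w^3$. Let $r$ solve the equation $h=1$ with $r(0)=1-\eps$ and $r'(0)=0$. For $\eps=0$ we get $r\equiv1$, and the linearized equation there is $v''+v=0$. By smooth dependence on the initial data,
\[
r(z)=1-\eps\cos z+O(\eps^2)\quad\text{in }C^2([-1,2]).
\]
Since $\pi/2<2<\pi$, for all small $\eps>0$ we have
\begin{equation}
\label{eq:signs}
|r'|<\tfrac12\ \text{ on }[-1,2],\qquad r''(0)>0,\qquad r'(2)>0,\qquad r''(2)<0.
\end{equation}

For $\delta\in[0,1]$, let $\Sg$ be the annulus given by $-\delta\leq z\leq2$. We study the form
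\[
\ind(u):=\int_\Sg\big(|\nabla u|^2-|B|^2u^2\big)\,da.
\]
It is diagonal with respect to Fourier series in $\alpha$. On the functions $v(z)\cos k\alpha$ and $v(z)\sin k\alpha$ it is given, up to the angular integral, by
\[
\ind_k(v):=\int_{-\delta}^2\Big\{w^2v'^2+\Big(\frac{k^2}{r^2}-|B|^2\Big)v^2\Big\}\,\frac rw\,dz.
\]
Note that $\ind_k\geq\ind_1$ for $k\geq1$. Among the functions with $\int v^2(r/w)\,dz=1$, let $\mu_1(\eps,\delta)$ be the minimum of $\ind_1$, and let $\mu_0(\eps,\delta)$ be the minimum of $\ind_0$ under the further condition $\int v\,(r/w)\,dz=0$. Both numbers depend continuously on $(\eps,\delta)$. For the cylinder of length $2$ we have $\mu_0(0,0)=\pi^2/4-1>0$. Fix $\eps>0$ so small that \eqref{eq:signs} holds and $\mu_0(\eps,0)>0$.

The function $N_1=w\cos\alpha$ satisfies $\Delta_\Sg N_1+|B|^2N_1=0$, so $w$ is a positive solution of the Euler--Lagrange equation of $\ind_1$. For $\delta=0$, integration by parts then gives
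\[
\ind_1(v)=\int_0^2r\,w^3\,\big((v/w)'\big)^2\,dz+\big[r\,w'\,v^2\big]_0^2.
\]
As $w'=-r'r''w^3$, we have $w'(0)=0$, and $w'(2)>0$ by \eqref{eq:signs}. Thus $\ind_1(v)\geq0$, with equality only if $v/w$ is constant and $v(2)=0$, that is, only if $v=0$. Hence $\mu_1(\eps,0)>0$.

Now fix $\delta>0$ so small that $\mu_0(\eps,\delta)$ and $\mu_1(\eps,\delta)$ are positive and $r'(-\delta)<0$. On functions of mean zero, $\ind$ is bounded below by a positive multiple of the squared $L^2$ norm. Since $|B|$ is bounded, the same holds for the $W^{1,2}$ norm. By the trace inequality, there is $\lambda>0$ such that
\begin{equation}
\label{eq:coercive}
\ind(u)>\lambda\int_{\ptl\Sg}u^2\,dl\qquad\text{whenever }u\neq0\text{ and }\int_\Sg u\,da=0.
\end{equation}

Next we construct the body. In a plane through the axis, consider the profile arc $\gamma(z):=(r(z),z)$, with endpoints $p_-:=\gamma(-\delta)$ and $p_+:=\gamma(2)$. Let $\nu_\pm$ be its outer unit tangents at $p_\pm$. Both have positive first coordinate, because $r'(-\delta)<0<r'(2)$. As $|r'|<1/2$, there is $c_0>0$ such that
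\[
\escpr{p-p_\pm,\nu_\pm}\leq-c_0\,|p-p_\pm|\qquad\text{for all }p\in\gamma.
\]
Hence, for large $R$, the closed disk $C_\pm$ of radius $R$ and center $p_\pm-R\,\nu_\pm$ contains $\gamma\setminus\{p_\pm\}$ in its interior. Its boundary is orthogonal to $\gamma$ at $p_\pm$. Take such an $R>1/\lambda$, so large that both centers have negative first coordinate. Then the mirror images of $C_\pm$ across the axis contain all of $\gamma$ in their interiors.

The intersection of these four disks is a convex set, symmetric about the axis and bounded by finitely many arcs of radius $R$. Its corners are disjoint from $\gamma$. We round them off in small neighborhoods, preserving the symmetry and the positivity of the curvature. Rotation of the resulting oval about the axis produces a strictly convex body $M$. By construction $\text{int}(\Sg)\subset\text{int}(M)$, the annulus meets $\ptl M$ orthogonally along $\ptl\Sg$, and $\II(N,N)=1/R$ there. Therefore
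\[
\indo(u,u)=\ind(u)-\frac1R\int_{\ptl\Sg}u^2\,dl,
\]
and $\Sg$ is strictly stable by \eqref{eq:coercive}.
\end{proof}

\begin{remark}
The mean convex side of this annulus is a ball which meets $\ptl M$ in two disks, in agreement with Theorem~\ref{th:main}. The other side is a solid torus. So the second conclusion of that theorem holds in general only for the mean convex side.
\end{remark}

\end{document}
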